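\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{A critical dimension for the singular constant $Q$-curvature problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\D}{\Delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\maketitle

\begin{abstract}
We study which Hausdorff dimensions occur for singular sets of complete conformal
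metrics of constant positive $Q$-curvature, with no assumption on the scalar
curvature. On $\Sn$, $n\ge5$, the dimensions above $\frac{n-4}2$ that occur form
exactly an interval $[d_c,n]$, where $\frac{n-4}2<d_c\le\frac{n(n-4)}{2(n-2)}$.
Below $d_c$ the scalar curvature is automatically positive. A gap above
$\frac{n-4}2$ is present on every closed manifold. Singular metrics below the gap
exist if and only if the conformal class contains a metric with $Q>0$. Singular
metrics above the gap exist in every conformal class on every closed manifold.
The corresponding results hold for the $Q$-curvatures of all orders $2m$ with
$4\le 2m<n$.
\end{abstract}

\tableofcontents

\section{Introduction}

The existence theory for constant $Q$-curvature in dimensions $n\ge5$ rests on the
maximum principle of Gursky and Malchiodi \cite{GM}, which holds when the scalar
curvature $R$ is nonnegative, $Q\ge0$ and $Q\not\equiv0$. Conformally invariant
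forms of these hypotheses are due to Hang and Yang \cite{HY} and to Li \cite{Li}.
Under the hypotheses of \cite{GM}, Hyder and Sire \cite{HS} constructed complete
conformal metrics of constant positive $Q$-curvature on the complement of a
submanifold of dimension $0<k<\frac{n-4}2$. Two questions are left by their work.
How large can a singular set be? Which closed manifolds carry such singular
metrics at all?

For the scalar curvature the first question has a classical answer. Schoen and Yau
\cite{SY} proved that if $\Sn\setminus\Lambda$ carries a complete conformal metric
of constant positive scalar curvature, then $\dim\Lambda\le\frac{n-2}2$. Here and
below $\dim$ is the Hausdorff dimension. Mazzeo and Pacard \cite{MP} obtained
solutions for submanifolds in this range, and more general closed sets are treated
in \cite{LZ}. For zero and negative scalar curvature there are criteria in terms
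of capacity \cite{Kar,Lab}.

For the $Q$-curvature, the analogous bound $\dim\Lambda\le\frac{n-4}2$ goes back to
Chang, Hang and Yang \cite{CHY}. Ma and Qing (see \cite[Theorem 4.4]{MQ}) proved it
for all complete conformal metrics with $Q\ge0$ and $R\ge0$. These results use the
sign of the scalar curvature of the \emph{singular} metric, which the equation does
not prescribe. Without that sign, Gonz\'alez, Mazzeo and Sire \cite{GMS} found
restrictions when $\Lambda$ is a submanifold and the conformal factor has an
asymptotic expansion. Their restrictions reflect the model
$\Sn\setminus\mathbb S^k\simeq\mathbb S^{n-k-1}\times\mathbb H^{k+1}$, which has
$Q>0$ exactly when $k<\frac{n-4}2$ or $k>\frac n2$ (see also \cite{BPS}). We shall
see that general closed sets do not follow the model. A range of forbidden
dimensions does exist, but it ends before $\frac{n-2}2$.

Here is the setting. Let $(M,g)$ be a closed connected Riemannian manifold of
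dimension $n$, and let $m$ be an integer with $2\le m<\frac n2$. Put
\[
a=\frac{n-2m}2,\qquad p=\frac{n+2m}{n-2m},\qquad
d_*=\frac{a(a+2)}{a+1}=a+1-\frac1{a+1}.
\]
Let $P$ be the conformally covariant operator of order $2m$ of \cite{GJMS}. It is
self-adjoint \cite{GZ}, its principal part is $(-\D)^m$, and the $Q$-curvature of
order $2m$ of $\hat g=u^{2/a}g$ is given by $Pu=aQ_{\hat g}u^p$. For $m=2$ it is
the Paneitz operator, and then $a=\frac{n-4}2$ and $d_*=\frac{n(n-4)}{2(n-2)}$.

We call a nonempty closed set $\Lambda\subsetneq M$ a \emph{singular set} if there
is a smooth function $u$ on $M\setminus\Lambda$ such that
\begin{equation}\label{main}
Pu=u^p,\quad u>0\quad\text{in }M\setminus\Lambda,\qquad
u^{2/a}g\ \text{ is complete.}
\end{equation}
Our main result is as follows.

\begin{thm}\label{thm-sphere}
There is a number $d_c=d_c(n,m)$ with $a<d_c\le d_*$ such that the following holds
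on the round sphere $\Sn$.
\begin{itemize}
\item[i)] If $u$ solves \eqref{main} and $\dim\Lambda<d_c$, then
$\dim\Lambda\le a$ and $u^{2/a}g$ has positive scalar curvature.
\item[ii)] Every $d\in[d_c,n]$ is the dimension of a singular set with connected
complement.
\end{itemize}
\end{thm}

The proof goes through the next theorem, in which nothing is assumed about
$(M,g)$.

\begin{thm}\label{thm-M}
There is $\ve_0=\ve_0(n,m)>0$ such that the following holds on every closed
connected manifold $(M,g)$.
\begin{itemize}
\item[i)] There is a singular set with $\dim\Lambda\le a$ if and only if $g$ is
conformal to a smooth metric with $Q>0$.
\item[ii)] There is no singular set with $a<\dim\Lambda<a+\ve_0$.
\item[iii)] Every nonempty closed set $K\subsetneq M$ is contained in a singular
set $\Lambda$ with $\dim(\Lambda\setminus K)\le d_*$. If $g$ is locally
conformally flat, $d_*$ can be replaced by $d_c$.
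\end{itemize}
\end{thm}

Thus the singular constant $Q$-curvature problem is solvable in every conformal
class, and every $d\in[d_*,n]$ occurs as a dimension. A flat torus, for example,
has a singular set of dimension $d_c$. It has none of dimension less than
$a+\ve_0$, because there $\int Pv=0$ for all smooth $v$.

For submanifolds the forbidden range is longer.

\begin{thm}\label{thm-sub}
A closed smooth submanifold of $M$ of dimension $k$ with $a<k\le a+2$ is never a
singular set.
\end{thm}

\begin{rem}
For $m=2$, Theorem \ref{thm-sub} excludes $\frac{n-4}2<k\le\frac n2$, and the
model shows that the upper endpoint is optimal. By Theorem \ref{thm-M}, all
dimensions in $[d_*,\frac n2]$ nevertheless occur for nonsmooth sets.
\end{rem}

\begin{rem}
The number $d_c$ is characterized by a local removability problem in $\R^n$
(Definition \ref{def-dc}). We do not determine its value. Note also that the part
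$\Lambda\setminus K$ in Theorem \ref{thm-M} is produced by the construction and
is not prescribed.
\end{rem}

Let us describe the proofs. The nonexistence statements use the test function
method for removable singularities, as in Harvey--Polking \cite{HP} and
Baras--Pierre \cite{BP}. In its usual form this method stops at dimension $a$. We
go further by multiplying the cut-off by a positive weight which is a subsolution
for the principal part of $P$ and which decays at a power rate near $\Lambda$. The
weight comes from a stopping time argument, and its derivatives are controlled by
Hedberg's trick \cite{Hed}.

The existence statements use neither a maximum principle nor the gluing of a model
solution as in \cite{MP,HS,Ao}. They rely on a feature that is absent for $m=1$.
The function $-|x|^{-2a}$ is the potential of a negative mass. Adding
$s^2|x|^{-2a-2}$ makes it bounded below, and the sum is still polyharmonic away
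from the origin. A cloud of such poles turns any positive function into a
supersolution outside a small set. The excess is then concentrated on a second
small set by a fixed point argument, based on an inequality of the type studied by
Kalton and Verbitsky \cite{KV}. The two steps are repeated inside the small sets.
Iterated local corrections of curvature are familiar from Lohkamp's work
\cite{Loh}, and iterative constructions of weak solutions of second order
equations with large singular sets appear in \cite{CL}.

\section{Preliminaries}

\subsection{Notation}

We write $|x-y|$ for the distance in $M$ or $\R^n$, $B_r(x)$ for open balls, and
$p'=\frac p{p-1}$. We shall often use
\[
a(p-1)=2m,\qquad ap=2mp'=n-a.
\]
The Riesz potential, on $M$ or on $\R^n$, is $I\mu(x)=\int|x-y|^{-2a}d\mu(y)$. The
Hausdorff content $\HH^d_\infty(E)$ is the infimum of $\sum r_i^d$ over all covers
of $E$ by open balls of radii $r_i$. A compact set of content less than $\ve$ has a
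compact neighborhood of content less than $\ve$. If points $x_i\in M$ have mutual
distances at least $\ell$, there are at most $C\ell^{-n}$ of them, and
\begin{equation}\label{net}
\sum_{\ell/2\le|x-x_i|\le R}|x-x_i|^{-\gamma}\le C\ell^{-n}R^{n-\gamma}
\qquad\text{for }0<\gamma<n .
\end{equation}

Completeness will be measured by the \emph{depth} of a continuous function $u\ge0$,
\[
\DD_\ve[u](x)=\inf\Big\{\int_\Gamma u^{1/a}ds:\ \Gamma\text{ joins $x$ to a point
$y$ with }|x-y|\ge\ve\Big\}.
\]
It is lower semicontinuous in $x$ and nondecreasing in $u$ and $\ve$, and
$\DD_\ve[tu]=t^{1/a}\DD_\ve[u]$.

\subsection{Powers of the distance}

In $\R^N\setminus\{0\}$ we have
\[
(-\D)^m|x|^{-\gamma}=c_N(\gamma)|x|^{-\gamma-2m},\qquad
c_N(\gamma)=\prod_{j=0}^{m-1}(\gamma+2j)(N-2-2j-\gamma).
\]
Since $m\ge2$,
\begin{equation}\label{signs}
c_n>0\ \text{ on }(0,2a)\cup(2a+2,2a+4),\qquad c_n<0\ \text{ on }(2a,2a+2).
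\end{equation}
Let $r$ be the distance to a submanifold of codimension $N$, possibly a point. In
Fermi coordinates, a function $v=v(r)$ satisfies
\begin{equation}\label{fermi}
Pv=(-\D_{\R^N})^mv+O\Big(r|\nabla^{2m}v|+\sum_{j<2m}|\nabla^jv|\Big).
\end{equation}
For small $\varsigma>0$ let $\Phi_{\gamma,y}(x)=\chi(|x-y|/\varsigma)|x-y|^{-\gamma}$,
where $0\le\chi\le1$ is smooth, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.
If $c_n(\gamma)\ne0$ and $A>0$, then \eqref{fermi} gives
\begin{equation}\label{Phi}
\operatorname{sgn}c_n(\gamma)\,P\Phi_{\gamma,y}\ge
\tfrac12|c_n(\gamma)|\,|x-y|^{-\gamma-2m}+A\Phi_{\gamma,y}-C
\quad\text{in }M\setminus\{y\},
\end{equation}
where $C$ depends on $g,\gamma,\varsigma,A$, but not on $y$.

We use Hedberg's inequality in the following form.

\begin{lem}\label{hedberg}
Let $\mu_i,\rho_i>0$ be finitely many numbers such that
$\sum_{\rho_i\le R}\mu_i\le C_0R^s$ for all $R>0$. Put
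$S(\gamma)=\sum\mu_i\rho_i^{-\gamma}$. Then for $0<s<\gamma\le\gamma'$,
\[
S(\gamma)\le C\,S(\gamma')^{\frac{\gamma-s}{\gamma'-s}},\qquad
C=C(C_0,s,\gamma,\gamma').
\]
\end{lem}

\begin{proof}
Split the sum at $\rho_i=R$ and sum the tail dyadically. This gives
$S(\gamma)\le R^{\gamma'-\gamma}S(\gamma')+CR^{s-\gamma}$. Now choose $R$ with
$R^{s-\gamma'}=S(\gamma')$.
\end{proof}

\subsection{The linearized operator}

For a smooth positive function $u$ on $M$ we set
\[
f[u]=Pu-u^p,\qquad L_u=P-pu^{p-1}.
\]
We call $u$ \emph{admissible} if $L_u$ is invertible. Since $P$ has discrete
spectrum, all small positive constants are admissible.

\begin{lem}\label{generic}
Let $u$ be admissible and let $w$ be smooth with $u+w>0$. Then $u+tw$ is
admissible for all but finitely many $t\in[0,1]$.
\end{lem}

\begin{proof}
The Fredholm operators $L_{u+tw}$ depend holomorphically on $t$ in a complex
neighborhood of $[0,1]$, and $L_u$ is invertible. The analytic Fredholm theorem
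applies.
\end{proof}

Let $L$ be invertible and differ from $P$ by a smooth potential or a smoothing
operator. By the standard parametrix construction, the kernel $G$ of $L^{-1}$ is
smooth off the diagonal and
\begin{equation}\label{green}
G(x,y)=(2c_0+o(1))|x-y|^{-2a}\quad\text{as }|x-y|\to0,
\end{equation}
where $c_0=c_0(n,m)>0$. In particular $G$ is bounded below and
$|G|\le C|x-y|^{-2a}$.

\subsection{The building block}

We need a potential for which the nonlinearity is weak and whose source is
nevertheless far away in the associated metric. It is constructed in the appendix.

\begin{lem}\label{block}
For every $\eta>0$ there is a nonzero function $0\le\nu\in C_c^\infty(B_2(0))$ on
$\R^n$ such that $Z=I\nu$ satisfies $I(Z^p)\le\eta Z$, and
$\int_\Gamma Z^{1/a}ds\ge1$ for every path $\Gamma$ from $\supp\nu$ to
$\partial B_2(0)$.
\end{lem}

\section{Removability of small singular sets}

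\subsection{General closed sets}

\begin{prop}\label{gap}
There is $\ve_0=\ve_0(n,m)\in(0,\frac12]$ with the following property. Let $V$ be
open in $M$ or $\R^n$, and let $\Lambda\subset V$ be compact with
$\HH^{a+\ve_0}(\Lambda)=0$. If $u\ge0$ is smooth and $Pu\ge u^p$ in
$V\setminus\Lambda$, then $u\in L^p_{loc}(V)$ and $Pu\ge u^p$ in the sense of
distributions in $V$.
\end{prop}

\begin{proof}
The statement is local. We work in a ball $B\Subset V$ of normal coordinates, so
small that the coefficients of the principal part $P_0$ of $P$ differ from those
of $(-\D)^m$ by at most $\eta_0(n,m)$, to be chosen. Fix $\xi\in C_c^\infty(B)$ with
$0\le\xi\le1$; we may assume that $\supp\xi$ meets $\Lambda$. Put
$\gamma=\frac74a$ and $d=a+\ve_0$, where $\ve_0\le\frac a2$ is also to be chosen.
Given a small $\delta>0$, cover $\Lambda\cap\supp\xi$ by finitely many distinct
dyadic cubes $T_i$ which meet it, with side lengths $r_i$ and
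$\sum r_i^d\le\delta$. In Steps 1 and 2 the constants depend only on $n$ and $m$.

\medskip\noindent\textbf{Step 1} (A family of cubes).
Let $\mu=\sum r_i^{d-n}\one_{T_i}dx$. For a dyadic cube $T$ with side length
$\ell_T$ and center $x_T$, put $\Theta(T)=\mu(T)\ell_T^{-\gamma}$. For $j\ge1$ let
$\FF_j$ consist of the maximal dyadic cubes with $\Theta(T)>2^{nj}$. Comparison with
the parent cube gives $\Theta(T)<2^{n(j+1)}$ for $T\in\FF_j$, so no cube belongs to
two of these families. The union $\FF$ of the $\FF_j$ is finite, because $\mu$ has
bounded density and compact support. Moreover
$\sum_{T\in\FF}\ell_T^\gamma\le\delta$.

Let $T'$ be any dyadic cube, and let $j_0$ be the least $j$, if there is one, such
that a member of $\FF_j$ is strictly contained in $T'$. By maximality
$\Theta(T')\le2^{nj_0}$. Hence
\begin{equation}\label{packing}
\sum_{T\in\FF,\ T\subset T'}\ell_T^\gamma\le
\ell_{T'}^\gamma+\sum_{j\ge j_0}2^{-nj}\mu(T')\le3\ell_{T'}^\gamma .
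\end{equation}
On the other hand $\Theta(T_i)\ge r_i^{d-\gamma}\ge r_i^{-a/4}$. So $T_i$ is
contained in at least $\frac a{4n}\log_2\frac1{r_i}-1$ members of $\FF$.

\medskip\noindent\textbf{Step 2} (The weight).
Let $\Psi$ be the convolution of $|x|^{-\gamma}$ with a standard mollifier. Since
$\gamma+2m<n$, \eqref{signs} shows that
\[
\Psi>0,\qquad|\nabla^j\Psi|\le C(1+|x|)^{-\gamma-j},\qquad
(-\D)^m\Psi\ge c(1+|x|)^{-\gamma-2m}.
\]
With $\rho_T(x)=\ell_T+|x-x_T|$, define
\[
\psi(x)=\sum_{T\in\FF}\Psi\Big(\frac{x-x_T}{\ell_T}\Big),\qquad
H=\Big(\sum_{T\in\FF}\ell_T^\gamma\rho_T^{-\gamma-2m}\Big)^{\frac1{2m}}.
\]
By \eqref{packing} we have $\sum_{\rho_T(x)\le R}\ell_T^\gamma\le CR^\gamma$ for all
$x$ and $R$. Together with Lemma \ref{hedberg}, this gives
\[
(-\D)^m\psi\ge cH^{2m},\qquad|\nabla^j\psi|\le CH^j\quad(1\le j\le2m).
\]
For $0<t\le1$ the function $\vp=e^{-t\psi}$ therefore satisfies
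\[
(-\D)^m\vp\le(-ct+Ct^2)H^{2m}\vp,\qquad
|\nabla^j\vp|\le CtH^j\vp\quad(1\le j\le 2m).
\]
We fix $t$ and $\eta_0$ so small that
\begin{equation}\label{sub}
P_0\vp\le-c_1H^{2m}\vp\quad\text{in }B,\qquad c_1>0 .
\end{equation}
If $T_i\subset T$, then the concentric dilates satisfy $3T_i\subset3T$. So Step 1
gives $\psi\ge c_2\log\frac1{r_i}-C$ on $3T_i$. We now choose
$\ve_0=\min\{\frac12,\frac a2,c_2t\}$, and obtain
\begin{equation}\label{decay}
\vp\le Cr_i^{\ve_0}\quad\text{on }3T_i .
\end{equation}

\medskip\noindent\textbf{Step 3} (The test function).
From now on constants may depend on $\xi$ and $g$, but not on $\delta$. Let
$\chi_i$ be standard cut-off functions, equal to $1$ on $2T_i$ and supported in
$3T_i$. Put
\[
\sigma=\xi\prod_i(1-\chi_i),\qquad H_0=\max_ir_i^{-1}\one_{3T_i}.
\]
The cubes $3T_i$ of any given size have bounded overlap. Hence
$\sum_ir_i^{-j}\one_{3T_i}\le CH_0^j$ for $j\ge1$, and so
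$|\nabla^j\sigma^n|\le C\sigma^{n-j}(1+H_0)^j$ for $j\le2m$. By \eqref{sub}, the
Leibniz rule and Young's inequality,
\begin{align}
P(\sigma^n\vp)&\le\sigma^n\vp\Big[-c_1H^{2m}
+C\sum_{j=0}^{2m-1}H^j\Big(\frac{1+H_0}\sigma\Big)^{2m-j}\Big]\notag\\
&\le C\sigma^{n-2m}\vp\,(1+H_0)^{2m}.\label{test}
\end{align}
By \eqref{decay},
\begin{equation}\label{cost}
\int\vp H_0^{n-a}\le C\sum r_i^{a+\ve_0}\le C\delta .
\end{equation}
The function $\sigma^n\vp$ has compact support in $B\setminus\Lambda$. Since
$2mp'=n-a$, Young's inequality gives
\begin{equation}\label{tested}
\int u^p\sigma^n\vp\le\int uP(\sigma^n\vp)
\le\frac12\int u^p\sigma^n\vp+C\int_B\vp\,(1+H_0)^{n-a}.
\end{equation}
Thus $\int u^p\sigma^n\vp\le C$.

\medskip\noindent\textbf{Step 4} (The limit).
Every cube of $\FF$ meets some $T_i$, and $\sum_{T\in\FF}\ell_T^\gamma\le\delta$.
So, as $\delta\to0$, we have $\sigma^n\vp\to\xi^n$ in
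$C^{2m}_{loc}(B\setminus\Lambda)$. Fatou's lemma gives $\int u^p\xi^n<\infty$, which
proves that $u\in L^p_{loc}(V)$.

By \eqref{test}, $P(\sigma^n\vp)\le C+C\vp H_0^{2m}$. The last term tends to zero
pointwise off $\Lambda$, and in $L^{p'}$ by \eqref{cost}. We may therefore apply
Fatou's lemma to both sides of the first inequality in \eqref{tested}, and get
$\int u^p\xi^n\le\int uP(\xi^n)$. Finally let $\vartheta\in C_c^\infty(B)$ with
$0\le\vartheta\le\frac12$, and take $\xi=1$ near $\supp\vartheta$. We apply the last
inequality with $(\vartheta+s\xi^n)^{1/n}$ in place of $\xi$ and let $s\to0$. This
gives $\int u^p\vartheta\le\int uP\vartheta$.
\end{proof}

The next two lemmas bring in completeness. The first is a capacity argument in the
spirit of \cite{SY}.

\begin{lem}\label{capacity}
If $u$ solves \eqref{main}, $\dim\Lambda<n-1$ and $u\in L^p(M)$, then
$\dim\Lambda\le a$.
\end{lem}

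\begin{proof}
The set $M\setminus\Lambda$ is connected and has full measure. Let $\rho$ be the
distance from a fixed point in the metric $u^{2/a}g$. By completeness, the function
$\rho_j=\min\{\rho/j,1\}$ equals $1$ near $\Lambda$, so it extends to a Lipschitz
function on $M$. We have $|\nabla\rho_j|\le u^{1/a}/j$ and $u^{1/a}\in L^{n-a}$.
Hence $\rho_j\to0$ in $W^{1,n-a}(M)$, and $\Lambda$ has zero $W^{1,n-a}$-capacity.
For $1<q<n$, a set of zero $W^{1,q}$-capacity has dimension at most $n-q$
\cite[Section 4.7]{EG}.
\end{proof}

\begin{lem}\label{positive}
If $u$ solves \eqref{main} and $\dim\Lambda<a+\ve_0$, then there is
$v\in C^\infty(M)$ with $v>0$ and $Pv>0$.
\end{lem}

\begin{proof}
By Proposition \ref{gap}, $\mu=Pu$ is a finite measure on $M$ with $\mu\ge u^p$.
Let $\Pi$ be the orthogonal projection onto $\ker P$, and let $G=(P+\Pi)^{-1}$. Then
$\Pi\mu=0$. The function $u^*(x)=\int G(x,y)d\mu(y)+\Pi u(x)$ is lower
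semicontinuous and equals $u$ outside $\Lambda$.

We claim that $u^*=\infty$ on $\Lambda$. If not, $I\mu(x)<\infty$ for some
$x\in\Lambda$. Let $q=\max\{1,\frac1a\}$, so that $2aq<n$. For every $r$, the
normalized $L^q(B_r(x))$ norm of $|\cdot-\,y|^{-2a}$ is at most $C|x-y|^{-2a}$. By
Minkowski's inequality, the averages of $u^{1/a}$ over the balls $B_r(x)$ are
bounded. Hence $\int u^{1/a}(y)|x-y|^{1-n}dy<\infty$. So $u^{1/a}$ is integrable
along almost every short geodesic from $x$, and almost every such geodesic meets
$M\setminus\Lambda$. This contradicts completeness.

It follows that $u^*\ge c>0$ on $M$, and so $\mu\ge c^p$. Choose smooth functions
$\mu_j\ge c^p$ converging weakly to $\mu$, and put $v_j=G\mu_j+\Pi u$. The kernel
$G$ is lower semicontinuous on $M\times M$ and bounded below, so
$\liminf_j\min v_j\ge\min u^*\ge c$. Also $Pv_j=\mu_j-\Pi\mu_j$, and
$\Pi\mu_j\to0$ uniformly. We take $v=v_j$ with $j$ large.
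\end{proof}

\subsection{Submanifolds}

\begin{proof}[Proof of Theorem \ref{thm-sub}]
Suppose that $u$ solves \eqref{main}, where $\Lambda$ is a submanifold of
dimension $k\in(a,a+2]$. Let $N=n-k$ and $r=\dist(\cdot,\Lambda)$. Choose $\beta$
with
\[
\max\{0,k-2a\}<\beta<k-a .
\]
Then $0<\beta<2$ and $\beta-2m>-N$, so $c_N(-\beta)<0$. With a radial mollifier
$\varrho$ on $\R^N$, put $Y(x)=\int(|x-y|^\beta-|y|^\beta)\varrho(y)dy$. This
function is smooth, radial and strictly subharmonic, and $Y(0)=0$. So it is
positive for $x\ne0$ and comparable to $|x|^2$ near $0$. Moreover
\[
|\nabla^jY|\le C(1+|x|)^{\beta-j},\qquad(-\D)^mY\le-c(1+|x|)^{\beta-2m}.
\]
By \eqref{fermi} there is $r_0>0$ such that $P(s^\beta Y(r/s))\le0$ whenever
$r,s\le r_0$. Thus $\vp_s=\chi(r/r_0)s^\beta Y(r/s)$ satisfies
$P\vp_s\le C\one_{\{r\ge r_0\}}$, with $C$ independent of $s$. Near $\Lambda$ we have
$\vp_s\le C_sr^2$ and $|\nabla^j\vp_s|\le C_sr^{-j}\vp_s$.

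Let $\sigma=1-\chi(r/\delta)$, and test the equation with $\sigma^n\vp_s$. For small
$\delta$, H\"older's inequality gives
\begin{align*}
\int u^p\sigma^n\vp_s&\le C+C_s\delta^{-2m}\int_{r\le2\delta}u\,\sigma^{n-2m}\vp_s\\
&\le C+C_s\,\delta^{(a+2-k)/p'}\Big(\int_{r\le2\delta}u^p\sigma^n\vp_s\Big)^{1/p}.
\end{align*}
Since $k\le a+2$, this shows first that $\int u^p\vp_s<\infty$. The last term then
tends to zero with $\delta$, so $\int u^p\vp_s\le C$. Letting $s\to0$ we get
$\int_{r\le r_0}u^pr^\beta<\infty$. Along almost every normal geodesic, therefore,
\[
\int_0^{r_0}(u^{1/a})^{n-a}\,r^{\beta+N-1}dr<\infty .
\]
As $\beta+N<n-a$, H\"older's inequality gives $\int_0^{r_0}u^{1/a}dr<\infty$. This
contradicts completeness.
\end{proof}

\section{Approximate solutions}

In this section we build supersolutions outside sets of small content.

\begin{defn}
We say that $(M,g)$ has property $(A_d)$ if the following holds. For every open set
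$U$, every compact set $F\subset U$ and all $A,\delta>0$, there are
$w\in C_c^\infty(U)$ and a compact set $E\subset U$ such that $w\ge-\delta$,
$\HH^d_\infty(E)<\delta$ and
\[
Pw\ge A(|w|+|w|^p+\one_F)-\delta\quad\text{in }M\setminus E .
\]
\end{defn}

\subsection{A cloud of poles}

\begin{prop}\label{cloud}
Every $(M,g)$ has property $(A_d)$ for all $d>d_*$.
\end{prop}

\begin{proof}
Let $\beta=2a+\tau$ and $\alpha=\beta+2$. Since $\beta(\alpha-a)/\alpha\to d_*$ as
$\tau\to0$, we can fix $\tau\in(0,1)$ with
\begin{equation}\label{tau}
d>\beta(\alpha-a)/\alpha .
\end{equation}
Then $\alpha<n$ and $c_n(\beta)<0<c_n(\alpha)$. Fix $\varsigma$ so that the closed
$2\varsigma$-neighborhood of $F$ lies in $U$. For small $\ell>0$ let
$x_1,\dots,x_J$ be a maximal subset of $F$ with mutual distances at least $\ell$.
Define $\theta$, $s$ and $r$ by
\[
\theta=\ell^{n+\tau/2},\qquad s^\beta=\ell^n,\qquad r^{\alpha-a}=s^\alpha,
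\]
and set
\[
w=\theta\sum_i\big(s^2\Phi_{\alpha,x_i}-\Phi_{\beta,x_i}\big),\qquad
E=\bigcup_i\overline{B_r(x_i)} .
\]
As $\ell\to0$ we have $J\theta\to0$, and
$Jr^d\le Cs^{-\beta+\alpha d/(\alpha-a)}\to0$ by \eqref{tau}.

Let $\rho(x)$ be the distance from $x$ to the nearest $x_i$. By \eqref{net}, all
the other points together contribute $O(\theta\ell^{-n})=o(1)$ to $w(x)$. Since
$s^2\rho^{-\alpha}-\rho^{-\beta}\ge-s^{-\beta}$ and $\theta s^{-\beta}=\ell^{\tau/2}$,
we obtain
\[
-o(1)\le w\le\theta s^2\rho^{-\alpha}+o(1).
\]
Outside $E$ we have $\theta s^2\rho^{a-\alpha}\le\theta s^{-\beta}=o(1)$. Hence there
\[
|w|^p\le C\,\theta s^2\rho^{-\alpha-2m}(\theta s^2\rho^{a-\alpha})^{p-1}+o(1)
=o(1)\,\theta s^2\rho^{-\alpha-2m}+o(1).
\]
On the other hand, \eqref{Phi} gives
\[
Pw\ge c\,\theta s^2\rho^{-\alpha-2m}+c\,\theta\rho^{-n-\tau}+A|w|-CJ\theta .
\]
On $F$ we have $\rho\le\ell$, so $\theta\rho^{-n-\tau}\ge\ell^{-\tau/2}$. Thus all
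the required inequalities hold when $\ell$ is small. To make $w$ smooth, we
multiply it by a cut-off with values in $[0,1]$ which vanishes near the points
$x_i$ and equals $1$ outside $E$.
\end{proof}

\subsection{The critical dimension}

\begin{defn}\label{def-dc}
A compact set $S\subset\R^n$ of measure zero is \emph{essential} if there are an
open set $V\supset S$ and a smooth function $u\ge0$ on $V\setminus S$ such that
$(-\D)^mu\ge u^p$ and $u\notin L^p_{loc}(V)$. We let $d_c$ be the infimum of the
dimensions of the essential sets.
\end{defn}

By Proposition \ref{gap}, $d_c\ge a+\ve_0$. On a locally conformally flat manifold,
any essential set can take the place of the poles used above.

\begin{prop}\label{cloud2}
If $g$ is locally conformally flat, then $(M,g)$ has property $(A_d)$ for all
$d>d_c$.
\end{prop}

\begin{proof}
Since $A$ and $\delta$ are arbitrary, we may split $F$ into finitely many compact
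pieces and add the resulting functions. By conformal covariance we may then assume
that $U\subset\R^n$ and $P=(-\D)^m$.

Let $S$, $V$ and $u$ be as in Definition \ref{def-dc}, with $\dim S<d$. Let
$W\ge0$ be the product of $u$ with a cut-off in $C_c^\infty(V)$ that equals $1$ near
$S$. After a rescaling, $W$ is supported in $B_1=B_1(0)$. Outside $S$ we have
$PW\ge W^p-C_1\one_{B_1}$, and $\int W^p=\infty$. Hence there is
$\phi\in C_c^\infty(\R^n)$ with
\[
\int\phi=1,\qquad\phi\le\tfrac12W^p-(C_1+1)\one_{B_1}\quad\text{outside }S .
\]
Since $W\le W^p+\one_{B_1}$, it follows that $PW\ge\phi+\frac14W+\frac14W^p$ outside
$S$.

Fix $0\le\zeta\in C_c^\infty(U)$ with $\zeta\ge A$ on $F$, and put
$\phi_s=s^{-n}\phi(\cdot/s)$. For each small $s$, a sufficiently fine Riemann sum
for $\zeta\,dy$ is a finitely supported measure $\mu\ge0$ on $\supp\zeta$ with
\[
|\phi_s*\mu-\zeta|\le\delta,\qquad\mu(B_s(x))\le Cs^n\quad\text{for all }x,
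\]
where $C$ does not depend on $s$. Let
\[
w(x)=s^{2m-n}\int W\Big(\frac{x-y}s\Big)d\mu(y).
\]
By H\"older's inequality, $w^p\le Cs^{2mp-n}\int W^p(\frac{x-y}s)d\mu(y)$. So,
outside $S'=\supp\mu+sS$,
\[
Pw\ge\zeta-\delta+\tfrac14s^{-2m}w+c\,s^{-2mp}w^p .
\]
For small $s$ this is the required inequality, and $w$ is supported in $U$. Since
$\dim S'<d$, the set $S'$ has a compact neighborhood $E\subset U$ with
$\HH^d_\infty(E)<\delta$. We cut off $w$ inside $E$.
\end{proof}

\subsection{Making the exceptional set deep}

\begin{lem}\label{wall}
There is $\kappa_0=\kappa_0(n,m)>0$ with the following property. Let
$a<d\le a+2$, let $V_0\Subset V_1$ be open, and let $A,\ve>0$. Then there is
$\delta>0$ such that, for every compact $E\subset V_0$ with
$\HH^d_\infty(E)<\delta$, there are a function $0\le w\in C_c^\infty(V_1)$ and a
compact set $E'$ with $E\subset E'\subset V_1$, $\HH^d_\infty(E')<\ve$, and
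\[
Pw\ge2^pw^p+Aw-\ve\ \text{ in }M\setminus E',\qquad
\DD_\ve[w]\ge\kappa_0\ \text{ on }E' .
\]
\end{lem}

\begin{proof}
Consider the finite covers of $E$ by balls $B_{r_i}(x_i)$ with $x_i\in E$ and
$\sum r_i^d\le2^d\delta$, and choose one with the least number of balls. For every
$x$ and $R$,
\begin{equation}\label{pack2}
\sum_{|x-x_i|+r_i\le R}r_i^d\le(2R)^d .
\end{equation}
Otherwise the sum would have at least two terms, and the corresponding balls could
be replaced by a single ball of radius $2R$. Let $E'$ be the union of the closed
balls.

Put $\alpha=2a+3$, so that $c_n(\alpha)>0$, and fix $\varsigma$ so that the closed
$2\varsigma$-neighborhood of $V_0$ lies in $V_1$. For small $\delta$ we can modify
$\Phi_{\alpha,x_i}$ inside $B_{r_i}(x_i)$ to a smooth function $\Phi_i$ with
$\Phi_i\ge(2r_i)^{-\alpha}$ on $B_{2r_i}(x_i)$. Let $w=\eta\sum r_i^{a+3}\Phi_i$.

Let $x\notin E'$ and $\rho_i=|x-x_i|>r_i$. By \eqref{pack2},
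$\sum_{\rho_i\le R}r_i^{a+3}\le4^{a+2}R^{a+3}$. So Lemma \ref{hedberg} gives
\[
w^p\le C(n,m)\,\eta^pX,\qquad X=\sum r_i^{a+3}\rho_i^{-\alpha-2m}.
\]
By \eqref{Phi},
\[
Pw\ge\tfrac12c_n(\alpha)\eta X+Aw-C\sum r_i^{a+3}.
\]
The differential inequality follows if we first fix $\eta=\eta(n,m)$ small and then
take $\delta$ small.

For small $\delta$ we also have $3r_i<\ve$. A path from $\overline{B_{r_i}(x_i)}$
that reaches distance $\ve$ from its starting point then crosses the annulus
$r_i<|x-x_i|<2r_i$, where $w\ge2^{-\alpha}\eta r_i^{-a}$. So we may take
$\kappa_0=(2^{-\alpha}\eta)^{1/a}$.
\end{proof}

\section{Fixed point arguments}

The next proposition replaces a nonnegative error by one with a small and deep
support.

\begin{prop}\label{fixed}
There is $\kappa_1=\kappa_1(n,m)>0$ with the following property. Let $u$ be
admissible, let $U$ be open, and let $0\le h\in C_c^\infty(U)$, $h\not\equiv0$. Let
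$d>a$ and $\ve>0$. Then there are an admissible $u'$ and a function
$0\le h'\in C_c^\infty(U)$, $h'\not\equiv0$, such that
\begin{itemize}
\item[i)] $f[u']=f[u]-h+h'$;
\item[ii)] $u'\ge(1-\ve)u$ on $M$, and $|u'-u|\le\ve$ on $M\setminus U$;
\item[iii)] $\HH^d_\infty(\supp h')<\ve$, and $\DD_\ve[u']>\kappa_1$ on $\supp h'$.
\end{itemize}
\end{prop}

\begin{proof}
We use three small parameters $\theta$, $\eta$ and $\ell$, chosen in this order.
Constants $C$ may depend on $g$, $u$ and $h$, but not on these parameters. The
symbol $o(1)$ refers to $\ell\to0$. Let $G=L_u^{-1}$, and let $\nu$ and $Z$ be given
by Lemma \ref{block}.

\medskip\noindent\textbf{Step 1} (The new source).
Take a maximal subset $\{x_i\}$ of $\supp h$ with mutual distances at least $\ell$.
Partition $\supp h$ into Borel sets contained in the balls $B_\ell(x_i)$. Let
$q_i\le C\ell^n$ be the integral of $h$ over the $i$-th set, and discard the indices
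with $q_i=0$. Define
\[
r_i^a\int\nu=q_i,\qquad\nu_i(\exp_{x_i}y)=r_i^{a-n}\nu(y/r_i),\qquad
h'=\sum\nu_i .
\]
Then $r_i=o(\ell)$ and $\int\nu_i=(1+o(1))q_i$, so $h'\to h$ weakly as measures.
Since $d>a$, we have $\sum r_i^d\to0$.

Let $Z_i=I\nu_i$, $b=\max_iZ_i$ and $\omega=1+b$. Each $x$ is at distance less than
$\ell/2$ from at most one $x_i$. For the other indices,
$Z_i(x)\le C\ell^n|x-x_i|^{-2a}$. Hence $\sum Z_i\le C\omega$ by \eqref{net}.

In a normal ball of fixed radius about $x_i$, the function $Z_i$ is comparable to
$r_i^{-a}Z(y/r_i)$. Outside the ball of half that radius it is comparable to $q_i$.
The inequality $I(Z^p)\le\eta Z$ is invariant under this rescaling, and letting
$|y|\to\infty$ in it gives $\int Z^p\le\eta\int\nu$. Therefore
$I(Z_i^p)\le C\eta Z_i+Cq_i^p\le C\eta Z_i$ on $M$ for small $\ell$. Summing over
$i$,
\begin{equation}\label{Ib}
I(b^p)\le C\eta\,\omega .
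\end{equation}

\medskip\noindent\textbf{Step 2} (The linear term).
We claim that $z=G(h'-h)$ satisfies
\begin{equation}\label{z}
c_0b-\theta\le z\le Cb+\theta
\end{equation}
for small $\ell$. Write $G=G_1+G_2$, where $G_1=\chi(|x-y|/\varsigma)G$ and
$\varsigma$ is small. By \eqref{green} and \eqref{net},
\[
c_0b-C\varsigma^{-2a}\ell^n\le G_1h'\le Cb+C\varsigma^{2m},\qquad
0\le G_1h\le C\varsigma^{2m}.
\]
The kernel $G_2$ is continuous, so $G_2(h'-h)\to0$ uniformly. Choosing first
$\varsigma$ and then $\ell$ gives \eqref{z}.

\medskip\noindent\textbf{Step 3} (The contraction).
Put $\NN(y)=(u+y)^p-u^p-pu^{p-1}y$. The function $u'=u+z+v$ satisfies i) if
\[
v=G\NN(z+v).
\]
We solve this equation in the set $\mathcal B$ of continuous functions with
$|v|\le\theta\omega$, using the norm $\sup|v|/\omega$. Assume that
$\theta\le c_0/2$ and $4\theta\le\min u$. For $v\in\mathcal B$, the function
$y=z+v$ satisfies
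\begin{equation}\label{y}
\tfrac12c_0b-2\theta\le y\le Cb+2\theta .
\end{equation}
Considering separately the sets $\{b\le\theta\}$ and $\{b>\theta\}$, we find
\[
|\NN(y)|\le C\theta^2+C_\theta b^p,\qquad
|\NN'(y)|\,\omega\le C\theta+C_\theta b^p .
\]
By \eqref{Ib},
\[
|G\NN(y)|\le(C\theta^2+C_\theta\eta)\,\omega,\qquad
|G|\big(|\NN'(y)|\,\omega\big)\le(C\theta+C_\theta\eta)\,\omega .
\]
We choose $\theta$ and then $\eta$ so that the two brackets are at most $\theta$
and $\frac12$, respectively. Then $v\mapsto G\NN(z+v)$ is a contraction of
$\mathcal B$. Its fixed point gives a positive function $u'$, which is smooth by
elliptic regularity.

If $L_{u'}\phi=0$, then $\phi=G(\NN'(y)\phi)$, and the second estimate forces
$\phi=0$. So $u'$ is admissible. Since $b=o(1)$ on $M\setminus U$, statement ii)
follows from \eqref{y} when $\theta$ is small. Finally, for small $\ell$, on
$B_{2r_i}(x_i)$ we have
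\[
u'\ge\tfrac12c_0Z_i\ge\tfrac14c_0\,r_i^{-a}Z(\cdot/r_i).
\]
Lemma \ref{block} now gives iii) with $\kappa_1=\frac12(c_0/4)^{1/a}$.
\end{proof}

With property $(A_d)$ we can treat errors of either sign.

\begin{prop}\label{step}
There is $\kappa=\kappa(n,m)>0$ with the following property. Suppose that $(M,g)$
has property $(A_d)$, where $a<d\le a+2$. Let $u$ be admissible, let $K$ be compact,
let $U$ be an open set containing $K\cup\supp f[u]$, and let $0<\ve<\frac12$. Then
there are an admissible $u'$ and a compact set $E\subset U$ such that
\begin{itemize}
\item[i)] $\supp f[u']\subset E$;
\item[ii)] $u'\ge(1-\ve)u$ on $M$, and $|u'-u|\le\ve$ on $M\setminus U$;
\item[iii)] $\HH^d_\infty(E)<\ve$, and $\DD_\ve[u']>\kappa$ on $E\cup K$.
\end{itemize}
\end{prop}

\begin{proof}
We first add to $u$ a large multiple of a nonnegative function in $C_c^\infty(U)$
that equals $1$ near $K$. By Lemma \ref{generic} this can be done so that the sum is
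admissible. So we may assume that $\DD_\ve[u]\ge1$ on $K$.

Let $F=\supp f[u]$. Choose open sets with
$F\subset V_0\Subset V_1\Subset U$, and $0\le\chi_1\in C_c^\infty(U)$ with
$\chi_1=1$ on $V_1$. By the implicit function theorem, for small $\lambda>0$ there
is an admissible $u_1$ with
\[
f[u_1]=f[u]+\lambda\chi_1,\qquad|u_1-u|\le\tfrac\ve4\min\{1,u\}.
\]
Choose $A\ge\max\{2^p,\,2\sup|f[u]|\}$ so large that
\[
(u_1+y)^p-u_1^p\le2y_+^p+A|y|\quad\text{for all }y>-u_1 .
\]
Let $\delta$ be given by Lemma \ref{wall} with $\frac12\min\{\ve,\lambda\}$ in place
of $\ve$. We decrease it so that $\delta\le\frac\lambda2$ and
$\delta\le\frac\ve4\min u_1$. Property $(A_d)$, applied to $F\subset V_0$, gives $w_1$
and $E_1$. Lemma \ref{wall}, applied to $E_1$, gives $w_2$ and $E_2\supset E_1$. The
function $w=w_1+w_2\in C_c^\infty(V_1)$ satisfies
\[
Pw\ge2w_+^p+A|w|+A\one_F-\lambda\one_{V_1}\quad\text{in }M\setminus E_2 .
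\]
By Lemma \ref{generic} there is $t\in[\frac12,1]$ such that $u_2=u_1+tw$ is
admissible. Outside $E_2$,
\[
f[u_2]\ge f[u]+\lambda\chi_1+t\big(Pw-2w_+^p-A|w|\big)
\ge f[u]+\tfrac A2\one_F\ge0 .
\]
Moreover $u_2\ge(1-\frac\ve4)u_1$ and $u_2\ge\frac12w_2$.

Since the depth is lower semicontinuous, $E_2$ has a compact neighborhood
$E_3\subset U$ with $\HH^d_\infty(E_3)<\frac\ve2$, on which
$\DD_\ve[u_2]>3^{-1/a}\kappa_0$. Let $0\le\chi_2\le1$ be smooth, equal to $0$ near
$E_2$ and to $1$ outside $E_3$. Then $h=\chi_2f[u_2]$ is nonnegative and belongs to
$C_c^\infty(U)$. We apply Proposition \ref{fixed} to $u_2$ and $h$, with $\frac\ve4$
in place of $\ve$; if $h\equiv0$ we take $u'=u_2$ and $h'=0$. We obtain
\[
f[u']=(1-\chi_2)f[u_2]+h' .
\]
Statements i)--iii) hold with $E=E_3\cup\supp h'$ and
$\kappa=6^{-1/a}\min\{1,\kappa_0,\kappa_1\}$.
\end{proof}

\section{Proofs of Theorems \ref{thm-sphere} and \ref{thm-M}}

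\begin{prop}\label{iterate}
Let $a\le d<a+1$, and suppose that $(M,g)$ has property $(A_{d'})$ for all $d'>d$.
Then every nonempty closed set $K\subsetneq M$ is contained in a singular set
$\Lambda$ with $\dim(\Lambda\setminus K)\le d$.
\end{prop}

\begin{proof}
Let $\ve_j=2^{-j-2}$ and $d_j=d+\ve_j$ for $j\ge0$. We start with an admissible
constant $u_0$ and with $U_0=M$. Suppose that $u_j$ is admissible and that $U_j$ is
an open set containing $K\cup\supp f[u_j]$. Proposition \ref{step}, with $d_j$ and
$\ve_j$, gives $u_{j+1}$ and a compact set $E_j$. Choose open sets $O_j\supset E_j$
and $O_j'\supset K$ such that $\HH^{d_j}_\infty(O_j)<\ve_j$, the set $O_j'$ lies
within distance $\ve_j$ of $K$, and $U_{j+1}=O_j\cup O_j'$ satisfies
\begin{equation}\label{nested}
\overline{U_{j+1}}\subset U_j,\qquad
\DD_{\ve_j}[u_{j+1}]>\kappa\ \text{ on }U_{j+1}.
\end{equation}
The set $\Lambda=\bigcap U_j$ is compact and contains $K$. Its part at distance
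more than $\ve_i$ from $K$ lies in $O_j$ for all $j\ge i$, so it has zero
$\HH^{d'}$ measure for every $d'>d$. Thus $\dim(\Lambda\setminus K)\le d$, and in
particular $\Lambda\ne M$.

On $M\setminus\overline{U_j}$, the functions $u_i$ with $i\ge j$ solve
$Pu_i=u_i^p$ and converge uniformly. Their limit $u$ is defined on
$M\setminus\Lambda$, and it satisfies $u\ge\frac12u_j$ for every $j$. By elliptic
regularity, $u$ is a smooth positive solution of $Pu=u^p$.

Suppose that $u^{2/a}g$ is not complete. Then there is a divergent path $\Gamma$ in
$M\setminus\Lambda$ with $\int_\Gamma u^{1/a}ds<\infty$. Since $u\ge\frac12u_0$, the
path has finite $g$-length and converges to a point $x\in\Lambda$. Every terminal
segment of $\Gamma$ contains a point at distance at least $\ve_j$ from $x$, for some
$j$. By \eqref{nested}, every terminal segment therefore has length at least
$2^{-1/a}\kappa$ in the metric $u^{2/a}g$. This is impossible for a path of finite
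length.
\end{proof}

We record a consequence of Definition \ref{def-dc} and Lemma \ref{capacity}. Let
$\Lambda\subset\Sn$ be a singular set with $a<\dim\Lambda<n-1$. Then
$u\notin L^p(\Sn)$. So the stereographic image of $\Lambda$, taken from a point
outside $\Lambda$, is essential. Thus, for singular sets of $\Sn$,
\begin{equation}\label{ess}
a<\dim\Lambda<n-1\quad\Longrightarrow\quad\dim\Lambda\ge d_c .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-M}]
Statement ii) follows from Proposition \ref{gap} and Lemma \ref{capacity}.

The first part of iii) follows from Propositions \ref{cloud} and \ref{iterate}.
Applied on $\Sn$ with $\dim K=d_*$, it gives a singular set of dimension
$d_*\in(a,n-1)$. So $d_c\le d_*$ by \eqref{ess}. The second part of iii) now follows
from Propositions \ref{cloud2} and \ref{iterate}.

The necessity in i) is Lemma \ref{positive}. For the sufficiency we may assume that
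$Q_g>0$. A small constant $u_0$ is then admissible and satisfies $f[u_0]>0$. We
repeat the proof of Proposition \ref{iterate} with $d=a$ and $K=\emptyset$. In place
of Proposition \ref{step} we use Proposition \ref{fixed} with $h=f[u_j]$, and we
take $E_j=\supp h'$. This is possible at every stage, because $f[u_{j+1}]=h'$ is
again nonnegative and not identically zero. The sets $U_j$ are nonempty, so we
obtain a singular set with $\dim\Lambda\le a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sphere}]
We have shown that $a+\ve_0\le d_c\le d_*<n-1$.

i) If $\dim\Lambda<d_c$, then $\dim\Lambda\le a$ by \eqref{ess}. By Proposition
\ref{gap}, $Pu$ is a positive measure on $\Sn$. The Green's function of $P$ on $\Sn$
is a positive multiple of the chordal distance to the power $-2a$. After
stereographic projection from any point outside $\Lambda$, the metric therefore
takes the form $v^{2/a}|dx|^2$ with $v=I\mu$. Here $\mu\ge0$ has a smooth positive
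density outside the image of $\Lambda$. Outside that image, let
$X(x)=\int|x-y|^{-2a-2}d\mu(y)$. Then
\[
-\D v=2a(2m-2)X,\qquad|\nabla v|^2<4a^2vX,
\]
the second relation by the Cauchy--Schwarz inequality. The scalar curvature has the
sign of $-\D v^{(n-2)/(2a)}$. This is the sign of
$-v\D v-\frac{2m-2}{2a}|\nabla v|^2$, which is positive.

ii) Let $K\subset\Sn$ be a Cantor set of dimension $d$. By Theorem \ref{thm-M} there
is a singular set $\Lambda\supset K$ with $\dim(\Lambda\setminus K)\le d_c\le d$. So
$\dim\Lambda=d$. The open set $\Sn\setminus K$ is connected. It remains connected
after the removal of a relatively closed set of dimension less than $n-1$.
\end{proof}

\section{Appendix: Construction of the building block}

\begin{proof}[Proof of Lemma \ref{block}]
Let $S\subset B_1(0)$ be a self-similar Cantor set of dimension $a$. Its natural
probability measure $\sigma$ satisfies $\sigma(B_r(x))\approx r^a$ for $x\in S$ and
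$r\le1$. Put $\rho=\dist(\cdot,S)$, and for $0<r\le1$ let
\[
\sigma_r(x)=r^{-n}\int\chi(|x-y|/r)\,d\sigma(y),\qquad Z_r=I\sigma_r .
\]
The function $\sigma_r$ is supported in $\{\rho\le2r\}$, and $\sigma_r\ge cr^{a-n}$
on $\{\rho\le r/2\}$. Summing over dyadic annuli, we find
\begin{equation}\label{Zr}
Z_r(x)\approx\int(r+|x-y|)^{-2a}d\sigma(y)\approx(r+\rho)^{-a}(1+\rho)^{-a},
\end{equation}
with constants independent of $r$.

Take $r=2^{-J}$ with $J$ large. Since $ap=n-a$, \eqref{Zr} gives
\[
Z_r^p\le C\sum_{j=0}^J\sigma_{2^{-j}}+C(1+|x|)^{-n-2m}.
\]
By \eqref{Zr} again, the potential of each term on the right is at most $CZ_r$. So
$I(Z_r^p)\le CJZ_r$. The function $\rho$ is $1$-Lipschitz. Hence, along any path
$\Gamma$ from $\supp\sigma_r$ to $\partial B_2(0)$,
\[
\int_\Gamma Z_r^{1/a}ds\ge c\int_{2r}^1\frac{d\rho}{r+\rho}\ge c_3J .
\]
Let $\nu=(c_3J)^{-a}\sigma_r$ and $Z=I\nu$. Then $\int_\Gamma Z^{1/a}ds\ge1$. Since
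$a(p-1)=2m$, we also have $I(Z^p)\le CJ^{1-2m}Z$. It remains to take $J$ large.
\end{proof}

\begin{thebibliography}{GJMS92}
\small

\bibitem[ACD+19]{Ao} W. Ao, H. Chan, A. DelaTorre, M. A. Fontelos, M. d. M.
Gonz\'alez and J. Wei, On higher-dimensional singularities for the fractional
Yamabe problem: a nonlocal Mazzeo--Pacard program, \emph{Duke Math. J.} 168 (2019).

\bibitem[BP84]{BP} P. Baras and M. Pierre, Singularit\'es \'eliminables pour des
\'equations semi-lin\'eaires, \emph{Ann. Inst. Fourier} 34 (1984).

\bibitem[BPS21]{BPS} R. Bettiol, P. Piccione and Y. Sire, Nonuniqueness of conformal
metrics with constant $Q$-curvature, \emph{Int. Math. Res. Not.} (2021).

\bibitem[CHY04]{CHY} S.-Y. A. Chang, F. Hang and P. Yang, On a class of locally
conformally flat manifolds, \emph{Int. Math. Res. Not.} (2004).

\bibitem[CL99]{CL} C.-C. Chen and C.-S. Lin, Existence of positive weak solutions
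with a prescribed singular set of semilinear elliptic equations,
\emph{J. Geom. Anal.} 9 (1999).

\bibitem[EG92]{EG} L. C. Evans and R. Gariepy, \emph{Measure Theory and Fine
Properties of Functions}, CRC Press, 1992.

\bibitem[GMS12]{GMS} M. d. M. Gonz\'alez, R. Mazzeo and Y. Sire, Singular solutions
of fractional order conformal Laplacians, \emph{J. Geom. Anal.} 22 (2012).

\bibitem[GJMS92]{GJMS} C. R. Graham, R. Jenne, L. Mason and G. Sparling, Conformally
invariant powers of the Laplacian, I: Existence, \emph{J. London Math. Soc.} 46
(1992).

\bibitem[GZ03]{GZ} C. R. Graham and M. Zworski, Scattering matrix in conformal
geometry, \emph{Invent. Math.} 152 (2003).

\bibitem[GM15]{GM} M. Gursky and A. Malchiodi, A strong maximum principle for the
Paneitz operator and a non-local flow for the $Q$-curvature,
\emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem[HY16]{HY} F. Hang and P. Yang, $Q$-curvature on a class of manifolds with
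dimension at least 5, \emph{Comm. Pure Appl. Math.} 69 (2016).

\bibitem[HP70]{HP} R. Harvey and J. Polking, Removable singularities of solutions of
linear partial differential equations, \emph{Acta Math.} 125 (1970).

\bibitem[Hed72]{Hed} L. I. Hedberg, On certain convolution inequalities,
\emph{Proc. Amer. Math. Soc.} 36 (1972).

\bibitem[HS21]{HS} A. Hyder and Y. Sire, Singular solutions for the constant
$Q$-curvature problem, \emph{J. Funct. Anal.} 280 (2021).

\bibitem[KV99]{KV} N. Kalton and I. Verbitsky, Nonlinear equations and weighted norm
inequalities, \emph{Trans. Amer. Math. Soc.} 351 (1999).

\bibitem[Kar17]{Kar} A. Karakhanyan, Singular Yamabe problem for scalar flat metrics
on the sphere, arXiv:1711.01669.

\bibitem[Lab05]{Lab} D. Labutin, Thinness for scalar-negative singular Yamabe
metrics, arXiv:math/0506226.

\bibitem[Li26]{Li} M. Li, On the positivity of Yamabe invariant and Paneitz
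operator, arXiv:2608.09279.

\bibitem[LZ26]{LZ} W. Li and H. Zhang, Singular Yamabe metrics on complements of
closed sets, arXiv:2610.21963.

\bibitem[Loh99]{Loh} J. Lohkamp, Scalar curvature and hammocks, \emph{Math. Ann.}
313 (1999).

\bibitem[MQ25]{MQ} S. Ma and J. Qing, Potential theory and applications in conformal
geometry, arXiv:2512.06188.

\bibitem[MP96]{MP} R. Mazzeo and F. Pacard, A construction of singular solutions for
a semilinear elliptic equation using asymptotic analysis,
\emph{J. Differential Geom.} 44 (1996).

\bibitem[SY88]{SY} R. Schoen and S.-T. Yau, Conformally flat manifolds, Kleinian
groups and scalar curvature, \emph{Invent. Math.} 92 (1988).

\end{thebibliography}

\end{document}
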